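\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\p}{\mathbb P}
\newcommand{\GG}{\mathbf G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}

\title{Eigenvalues of typical elements in word balls of arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
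Consider $\SL_3(\Z)$, or a cocompact irreducible arithmetic lattice of any rank, or a finitely generated Zariski-dense subgroup of one of these. For every finite generating set, we show that a uniformly chosen element of a large word ball has eigenvalue moduli within bounded factors of its singular values, and avoids any given proper subvariety, with probability close to one. In particular, most elements of a large word ball of $\SL_3(\Z)$ are hyperbolic and have an irreducible characteristic polynomial.
\end{abstract}

\noindent\textbf{Keywords}: Spectral radius, Word metric, Genericity, Higher rank lattices\\
\noindent\textbf{AMS classification}: 20P05, 22E40, 20F69, 60B15.

\tableofcontents

\section{Statement of the results}

Let $\GG\subset\GL_d$ be a connected semisimple algebraic group defined over $\Q$. We always assume that $\GG$ is \emph{$\Q$-simple}: its Lie algebra is non-zero and has no proper non-zero ideal defined over $\Q$. Let $\Gamma\subset\GL_d(\Z)$ be a finitely generated Zariski-dense subgroup of $\GG$. Its index in $\GG(\Z)$ may be finite or infinite. Fix an arbitrary finite symmetric generating set $S$ of $\Gamma$. We write $|g|$ for the word length, $B_n=\{g\in\Gamma;\ |g|\le n\}$ for the word ball, and $\p_n$ for the uniform probability measure on $B_n$. The moduli of the eigenvalues of a matrix $g$ are $\rho(g)=\rho_1(g)\ge\dots\ge\rho_d(g)$, and its singular values are $\|g\|=a_1(g)\ge\dots\ge a_d(g)$.\\

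\noindent A typical element of $\Gamma$ can be produced either by a random walk $L_n$ or by sampling from $\p_n$. In the first model the eigenvalues are well understood. Aoun \cite[Theorem 1.4]{aoun} proved that $\|L_n\|/\rho(L_n)$ is tight for strongly irreducible walks with a first moment. This is the estimate that carries the central limit theorem from the norm to the spectral radius. Its proof uses the independence of the two halves of the walk, and the measure $\p_n$ comes with no such independence.

We prove the same estimate for $\p_n$, for every $S$, under the following hypothesis.

\begin{itemize}
\item[(H)] Either the real rank of $\GG$ is at most two, or $\GG$ is anisotropic over $\Q$, that is, $\GG(\R)/\GG(\Z)$ is compact.
\end{itemize}

\noindent The second alternative puts no restriction on the rank.

\begin{theo}\label{main}
Assume \textup{(H)}. For every non-zero real algebraic representation $\pi$ of $\GG$,
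$$\lim_{\epsilon\to0}\ \limsup_{n\to+\infty}\ \p_n\big(|\tr\pi(g)|\le\epsilon\|\pi(g)\|\big)=0.$$
Consequently the same holds with $\rho(\pi(g))$ in place of $|\tr\pi(g)|$.
\end{theo}

\noindent Exterior powers then give control of all the eigenvalues.

\begin{theo}\label{vector}
Assume \textup{(H)}. Then
$$\lim_{M\to+\infty}\ \limsup_{n\to+\infty}\ \p_n\Big(\max_{1\le i\le d}\big|\ln\rho_i(g)-\ln a_i(g)\big|>M\Big)=0.$$
Moreover, there is $c>0$ such that $\p_n(\rho(g)\ge e^{cn})\to1$.
\end{theo}

\noindent The same method rules out algebraic coincidences, such as a repeated eigenvalue, unless they hold on all of $\GG$.

\begin{theo}\label{variety}
Assume \textup{(H)}. Every Zariski-closed subset $\mathcal V\subsetneq\GG$ satisfies
$$\frac{\#(\mathcal V\cap B_n)}{\#B_n}\underset{n\to+\infty}{\longrightarrow}0.$$
\end{theo}

\begin{coro}\label{sl3}
Let $S$ be any finite symmetric generating set of $\SL_3(\Z)$. There is $c>0$ such that, with $\p_n$-probability tending to one, $g$ has an irreducible characteristic polynomial, has no eigenvalue of modulus one, and satisfies $\rho(g)\ge e^{cn}$.
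\end{coro}

\begin{remark}
By Margulis's arithmeticity theorem \cite{margulis}, these results apply to the irreducible lattices of a connected semisimple Lie group with trivial centre and no compact factor, in two cases: all lattices when the real rank is two, and all cocompact lattices when it is larger. They also apply to $\mathrm{Sp}_4(\Z)$ and to the finitely generated Zariski-dense subgroups of all these groups. By \eqref{growth} below, balls may be replaced by spheres.
\end{remark}

\begin{remark}
For random walks, statements like Theorem \ref{variety} and Corollary \ref{sl3} are due to Rivin \cite{rivin}, Kowalski \cite{kowalski} and Aoun \cite{aoun-transience}, among others. For balls defined by a matrix norm, see Gorodnik--Nevo \cite{gorodnik-nevo}.

For word balls, the genericity theorems we know of rely on negative curvature. These are the results of Gekhtman--Taylor--Tiozzo \cite{gtt,gtt2}, Yang \cite{yang}, Choi \cite{choi} for mapping class groups, and Cantrell--Sert \cite{cantrell-sert} for linear representations of hyperbolic groups. Lattices in simple Lie groups of higher rank have no non-elementary action on a hyperbolic space \cite{haettel}. In such lattices, the lemma of Abels--Margulis--Soifer \cite{ams} produces a positive proportion of good elements in $B_n$. To our knowledge, a proportion tending to one for arbitrary $S$ was not known in any of them.
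\end{remark}

\begin{remark}\label{limits}
Hypothesis \textup{(H)} excludes $\SL_d(\Z)$ for $d\ge4$, and we do not settle that case. Remark \ref{obstruction} locates the difficulty. We obtain no rate of convergence, and we do not prove a limit law for the singular values under $\p_n$. Theorem \ref{vector} does show that any such law, at a scale tending to infinity, holds for the eigenvalues as well. The assumption of $\Q$-simplicity cannot be removed from Theorem \ref{variety}; see Example \ref{product}.
\end{remark}

\noindent Here is the idea of the proof. Suppose that a positive proportion of $B_n$ satisfies some algebraic constraint. We move the last $k$ letters of each such element to the front, separated from the rest by a bounded connecting element. The new element satisfies a translate of the constraint. That translate determines an integer vector, and this vector essentially reveals where the connector was placed. Letting $k$ vary, we find more elements in a ball than it can contain.

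Several ingredients are borrowed. The choice of a minimal constraint goes back to Furstenberg's proof that stationary measures do not charge subspaces. Finite sets of connectors come from \cite{ams}. The fact that a generic product determines its factors once their Cartan projections are known is due to Quint \cite{quint}, and we reprove it in the form we need. Counting words with inserted letters is a familiar device in negative curvature, for instance in \cite{choi}. The additional step here is to recover the Cartan projection from the constraint.

\section{Preliminary reduction}\label{reduction}

This section derives all the results above from Theorem \ref{key}, which bounds the number of ways to factor an element of $\Gamma$ once one vector is prescribed.\\

\noindent By the Tits alternative, $\Gamma$ contains a non-abelian free group and so is not amenable. Hence there is $c_0>0$ such that, for all $m,n\ge0$,
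\begin{equation}\label{growth}
\#B_{n+1}\ge(1+c_0)\,\#B_n,\qquad \#B_{n+m}\le\#B_m\,\#B_n.
\end{equation}
For $D\subset\Gamma$, put $\overline d(D)=\limsup_n\p_n(D)$. The second inequality gives
\begin{equation}\label{translate}
\overline d(aDb)\le\#B_{|a|+|b|}\ \overline d(D)\qquad(a,b\in\Gamma).
\end{equation}

\begin{theo}\label{key}
Assume \textup{(H)}. Let $E$ be a representation of $\GG$ defined over $\Q$, and let $p\in E(\Q)$ be a vector that is not fixed by $\GG$. There exist a finite set $F\subset\Gamma$, a map $s:\Gamma\times\Gamma\to F$ and a constant $C$ with the following property. For $z\in\Gamma$ and $q\in E(\R)$, let $\mathcal X(z,q)$ be the set of $x\in\Gamma$ for which some $y\in\Gamma$ satisfies
$$x\,s(x,y)\,y=z\qquad\text{and}\qquad x\,s(x,y)\,p=q.$$
Then
$$\sum_{x\in\mathcal X(z,q)}\frac1{1+|x|}\le C.$$
\end{theo}

\noindent We treat Theorems \ref{main} and \ref{variety} together, using the following data:
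\begin{itemize}
\item a metrizable space $\mathcal Y$, with commuting left and right actions of $\Gamma$ by homeomorphisms;
\item a map $\iota:\Gamma\to\mathcal Y$ such that $\iota(agb)=a\,\iota(g)\,b$;
\item a family $\mathcal F$ of closed subsets of $\mathcal Y$ that is stable under finite intersections and under the translations $Z\mapsto aZb$, and has no infinite strictly decreasing chain.
\end{itemize}
For a closed set $Z\subset\mathcal Y$, define
$$\delta(Z)=\inf\big\{\overline d(\iota^{-1}(U));\ U\supset Z\text{ open}\big\}.$$
This function is monotone and finitely subadditive, and $\delta(\emptyset)=0$. By \eqref{translate}, $\delta(aZb)=0$ if and only if $\delta(Z)=0$.

\begin{prop}\label{invariant}
Assume \textup{(H)}. Every $Z\in\mathcal F$ with $\delta(Z)>0$ contains a non-empty $Z'\in\mathcal F$ whose left stabilizer $\{\gamma\in\Gamma;\ \gamma Z'=Z'\}$ is Zariski dense in $\GG$.
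\end{prop}

\begin{proof}[Proof of Proposition \ref{invariant} modulo Theorem \ref{key}]
After shrinking $Z$, we may assume that it is minimal among the members of $\mathcal F$ with $\delta>0$. Let $\Lambda$ be its left stabilizer. We suppose that $\Lambda$ is not Zariski dense and show that $\delta(Z)=0$, which is a contradiction.\\

\noindent\emph{Step 1: distinct translates are almost disjoint.} Every translate $aZb$ is also minimal. The intersection of two distinct translates is a proper subset of at least one of them, so $\delta$ vanishes on it. We need the following consequence.

\begin{itemize}
\item[$(*)$] For every finite set $\mathcal P\subset\Gamma\times\Gamma$ and every $\eta>0$, there are an open set $U\supset Z$ and a set $D\subset\Gamma$ with $\overline d(D)\le\eta$ such that the following holds. If $z\notin D$ and $\iota(z)\in aUb\cap a'Ub'$ with $(a,b),(a',b')\in\mathcal P$, then $aZb=a'Zb'$.
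\end{itemize}

\noindent To prove it, let $\mathcal T=\{aZb;\ (a,b)\in\mathcal P\}$. Choose an open set $O$ that contains the intersections of all pairs of distinct members of $\mathcal T$, and such that $D=\iota^{-1}(O)$ satisfies $\overline d(D)\le\eta$. The closed sets $W\setminus O$, for $W\in\mathcal T$, are pairwise disjoint. They therefore have pairwise disjoint open neighbourhoods $O_W$. The set
$$U=\bigcap_{(a,b)\in\mathcal P}a^{-1}(O\cup O_{aZb})\,b^{-1}$$
has the required property.

Given $U$, we write $A_n=B_n\cap\iota^{-1}(U)$. By the definition of $\delta$, we have $\limsup_n\#A_n/\#B_n\ge\delta(Z)$.\\

\noindent\emph{Step 2: $\Lambda$ is finite.} Fix $k\ge1$ and $\eta>0$, and apply $(*)$ to the pairs $(t^{-1},1)$ with $t\in B_k$. For $n\ge k$, every $g\in A_n$ can be written $g=ty$ with $t\in B_k$ and $y\in B_{n-k}$. Then $\iota(y)\in t^{-1}U$. If $y\notin D$, all the $t\in B_k$ with this property give the same translate $t^{-1}Z$, so there are at most $\#\Lambda$ of them. Hence
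$$\#A_n\le\#\Lambda\,\#B_{n-k}+\#B_k\,\#(D\cap B_n).$$
By \eqref{growth}, this gives $\delta(Z)\le\#\Lambda\,(1+c_0)^{-k}+\eta\,\#B_k$. Letting $\eta\to0$ and then $k\to+\infty$, we get $\delta(Z)=0$.\\

\noindent\emph{Step 3: $\Lambda$ is infinite.} Let $\fg$ be the Lie algebra of $\GG$ and $\fh$ that of the Zariski closure of $\Lambda$. Then $\fh$ is defined over $\Q$, non-zero and different from $\fg$, so it is not an ideal. The group $\Gamma$ preserves the lattice of integer matrices in $\fg$, and hence a lattice in $E=\bigwedge^{\dim\fh}\fg$. Let $p$ be a primitive vector of this lattice on the line $\bigwedge^{\dim\fh}\fh$. It is not fixed by $\GG$.

The left stabilizer of $aZb$ is $a\Lambda a^{-1}$. So if $aZb=a'Zb'$, then $\Ad(a)\fh=\Ad(a')\fh$, and the primitive vectors $ap$ and $a'p$ are collinear. In other words,
\begin{equation}\label{read}
aZb=a'Zb'\quad\Longrightarrow\quad ap=\pm a'p.
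\end{equation}

Let $F$, $s(\cdot,\cdot)$ and $C$ be given by Theorem \ref{key} for this vector $p$, and put $R=\max_{s\in F}|s|$. Fix $J\ge1$ and $\eta>0$, and apply $(*)$ to the pairs $(xs,x^{-1})$ with $x\in B_J$ and $s\in F$.

Let $g\in A_n\setminus B_J$ and $1\le k\le J$. Cut a fixed geodesic word for $g$ so that $g=yx$, with $|x|=k$ and $|y|=|g|-k$. With $s=s(x,y)$, set
$$z(g,k)=xsy=xs\,g\,x^{-1}.$$
This element lies in $B_{n+R}$, and its image under $\iota$ lies in $xsUx^{-1}$.

Now fix $z\in B_{n+R}$. A pair $(g,k)$ with $z(g,k)=z$ is determined by $(x,s)$, because $g=(xs)^{-1}zx$ and $k=|x|$. In particular there are at most $\#F\,\#B_J$ such pairs. If $z\notin D$, then $(*)$ shows that all these pairs give the same translate $xsZx^{-1}$. By \eqref{read}, they give the same vector $xsp=\pm q$ up to sign. Thus $x\in\mathcal X(z,q)\cup\mathcal X(z,-q)$, and Theorem \ref{key} yields
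$$\sum_{(g,k);\ z(g,k)=z}\frac1{1+k}\le2C\,\#F\qquad(z\notin D).$$
Summing over all $z\in B_{n+R}$, we obtain
$$(\#A_n-\#B_J)\sum_{k=1}^J\frac1{1+k}\le2C\,\#F\,\#B_{n+R}+\#F\,\#B_J\,\#(D\cap B_{n+R}).$$
Divide by $\#B_n$, use \eqref{growth}, and let $n\to+\infty$ and then $\eta\to0$. This leaves
$$\delta(Z)\sum_{k=1}^J\frac1{1+k}\le2C\,\#F\,\#B_R.$$
The right-hand side does not depend on $J$, so $\delta(Z)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal A$ be the real algebra spanned by $\pi(\GG(\R))$. Take for $\mathcal Y$ the projective space of $\mathcal A$, with the actions by left and right multiplication, and put $\iota(g)=[\pi(g)]$. Let $\mathcal F$ consist of the projective subspaces, including the empty one, and let $Z=\{[T];\ \tr T=0\}$.

Suppose that $\delta(Z)>0$. Proposition \ref{invariant} provides a non-zero $T\in\mathcal A$ such that $\tr(\pi(\gamma)T)=0$ for all $\gamma$ in a Zariski-dense subgroup. It follows that $\tr(T'T)=0$ for all $T'\in\mathcal A$. By Mostow's theorem \cite{mostow}, $\mathcal A$ is stable under transposition for a suitable scalar product. Taking $T'=T^t$ gives $T=0$, a contradiction.

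Hence $\delta(Z)=0$. Since $\mathcal Y$ is compact, every open neighbourhood of $Z$ contains $\{[T];\ |\tr T|\le\epsilon\|T\|\}$ for $\epsilon$ small. This proves the first assertion. The second follows from $|\tr T|\le\rho(T)\dim\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vector}]
For $\pi=\bigwedge^i\R^d$, the ratio $\rho(\pi(g))/\|\pi(g)\|$ equals $\prod_{j\le i}\rho_j(g)/a_j(g)$ and is at most one. Theorem \ref{main}, applied for each $i$, gives the first assertion.

There are at most $(3e^{2cn})^{d^2}$ integer matrices of norm at most $e^{2cn}$. By \eqref{growth}, this number is $o(\#B_n)$ when $2cd^2<\ln(1+c_0)$. Also $\p_n(\rho(g)\le e^{-cn}\|g\|)\to0$ by Theorem \ref{main}. The second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{variety}]
Take $\mathcal Y=\Gamma$ with the discrete topology and $\iota$ the identity, so that $\delta=\overline d$. Let $\mathcal F$ consist of the intersections of $\Gamma$ with Zariski-closed sets. If $\overline d(\mathcal V\cap\Gamma)>0$, then by Proposition \ref{invariant} the set $\mathcal V$ contains a coset of a Zariski-dense subgroup. This forces $\mathcal V=\GG$.
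\end{proof}

\begin{proof}[Proof of Corollary \ref{sl3}]
If the characteristic polynomial of $g\in\SL_3(\Z)$ is reducible, it has a rational root, which must be $\pm1$. If $g$ has a non-real eigenvalue of modulus one, its real eigenvalue is $1$. So it suffices to apply Theorem \ref{variety} to $\mathcal V=\{\det(g^2-1)=0\}$, together with Theorem \ref{vector}.
\end{proof}

\section{Estimates on generic products}

Here we construct the connectors of Theorem \ref{key} and collect the estimates needed to compare two factorizations. We use the structure theory of real semisimple groups as found in \cite{borel-tits,knapp}.\\

\noindent Let $G=\GG(\R)$. From now on, $\fg$ and $E$ denote the real points of the Lie algebra and of the representation. Write $G=K\exp(\fa^+)K$ for a Cartan decomposition and $\kappa:G\to\fa^+$ for the Cartan projection. The dimension of $\fa$ is the real rank. For the Euclidean norm on $\fa$ given by the Killing form,
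\begin{equation}\label{lipschitz}
\|\kappa(g_1gg_2)-\kappa(g)\|\le\|\kappa(g_1)\|+\|\kappa(g_2)\|.
\end{equation}
In particular $\|\kappa(x)\|=O(|x|)$ for $x\in\Gamma$.

Let $\fn$ and $\fn^-$ be the sums of the positive and of the negative restricted root spaces, $N$ and $N^-$ the corresponding groups, and $L$ the centralizer of $\fa$ in $G$. The product map identifies $N^-\times L\times N$ with the set $\Omega$ of real points of a Zariski-open subset of $\GG$, and its inverse is given by regular functions.

Fix a norm on $E$. Write $v_\chi$ for the component of $v\in E$ in the weight space of $\chi\in\fa^*$. With $p$ as in Theorem \ref{key} and $k\in K$, define
$$\Sigma(k)=\{\chi\in\fa^*;\ (nk^{-1}p)_\chi\ne0\text{ for some }n\in N\}.$$
Only finitely many such sets occur. Let $\Sigma(k)^\perp\subset\fa$ be the common kernel of the elements of $\Sigma(k)$. The next lemma is the only place where (H) enters.

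\begin{lemma}\label{weights}
Let $k\in K$.
\begin{enumerate}
\item For every non-zero $X\in\fa^+$, we have $\max_{\chi\in\Sigma(k)}\chi(X)>0$.
\item If $\GG$ is anisotropic over $\Q$, then $\Sigma(k)^\perp=0$.
\end{enumerate}
In particular, $\dim\Sigma(k)^\perp\le1$ under \textup{(H)}.
\end{lemma}

\begin{proof}
Put $p'=k^{-1}p$.

1. Decompose $E$ into irreducible real representations $E_i$. Let $I$ be the set of indices for which the component $p'_i$ of $p'$ is non-zero. For $i\in I$, the span of $Np'_i$ contains a non-zero $N$-fixed vector. Such a vector lies in the space of the highest restricted weight $\chi_i$ of $E_i$. Thus $\chi_i\in\Sigma(k)$.

Suppose that $X\in\fa^+$ satisfies $\chi_i(X)\le0$ for all $i\in I$. On each such $E_i$, the operator $X$ is diagonalizable, has non-positive eigenvalues and has trace zero, so it vanishes. Therefore $X$ annihilates the span of $Gp'=Gp$. This span is also the span of $\Gamma p$, so its annihilator in $\fg$ is an ideal defined over $\Q$. The ideal is proper because $p$ is not fixed by $\GG$. Hence it is zero, and $X=0$.

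2. The stabilizer of $p$ is a proper $\Q$-subgroup of $\GG$. Since $\GG$ is anisotropic, $\GG(\Q)$ has no non-trivial unipotent element, so this stabilizer is reductive. By \cite{mostow}, its Lie algebra is stable under some Cartan involution of $\fg$. The Killing form of $\fg$ is therefore non-degenerate on it.

Conjugating by $k^{-1}$, we get $\fg=\fh'\oplus\fq$, where $\fh'=\{Y\in\fg;\ Yp'=0\}$ and $\fq\neq0$ is the orthogonal complement of $\fh'$. We have $[\fh',\fq]\subset\fq$, so the subalgebra generated by $\fq$ is an ideal. Being invariant under $\Ad(k)$, this ideal is also generated by the rational subspace $\Ad(k)\fq$. It is thus defined over $\Q$, and so $\fq$ generates $\fg$.

Let $X\in\Sigma(k)^\perp$. Then $Xnp'=0$, that is $\Ad(n^{-1})X\in\fh'$, for all $n\in N$. It follows that $X\in\fh'$ and $[X,\fn]\subset\fh'$.

Take $Y\in[X,\fq]$. Then $Y\in\fq$, and we can write $Y=Y^++Y^-$ with $Y^+\in[X,\fn]$ and $Y^-\in[X,\fn^-]$. The space $[X,\fn]$ is the sum of the positive root spaces on which $X$ acts non-trivially. It is orthogonal to itself and is paired non-degenerately with $[X,\fn^-]$. As $Y$ is orthogonal to $[X,\fn]\subset\fh'$, we get $Y^-=0$. Then $Y\in\fh'\cap\fq=0$. So $X$ centralizes $\fq$, hence all of $\fg$, and $X=0$.

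For the last assertion, note that $\fa\neq0$ because $\Gamma$ is infinite and discrete in $G$. By item 1, $\Sigma(k)$ contains a non-zero weight, which settles the case of real rank at most two.
\end{proof}

\begin{prop}\label{connectors}
There are a finite set $F\subset\Gamma$, a compact set $Q\subset G$ and a constant $c>0$ with the following property. For all $x,y\in\Gamma$, one can find $s\in F$, a set $\Sigma$ of the form $\Sigma(k)$, and elements $b,b_*,f\in Q$ such that
$$xsy=b\,e^{\kappa(x)+\kappa(y)}\,b_*,\qquad xs=b\,e^{\kappa(x)}f,\qquad\|(fp)_\chi\|\ge c\quad\text{for all }\chi\in\Sigma.$$
\end{prop}

\begin{proof}
Fix $(k_2,k_3)\in K\times K$, and consider the following conditions on $s$:
$$k_2sk_3=n^-ln\in\Omega,\qquad(lnk_3^{-1}p)_\chi\ne0\quad\text{for all }\chi\in\Sigma(k_3).$$
The element $l$ preserves each weight space. By the definition of $\Sigma(k_3)$, each condition therefore defines a non-empty Zariski-open subset of $\GG$. Since $\GG$ is connected and $\Gamma$ is Zariski dense, some $s\in\Gamma$ satisfies all of them.

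With this $s$ and this set of weights held fixed, the conditions remain true on a compact neighbourhood of $(k_2,k_3)$. Cover $K\times K$ by finitely many such neighbourhoods. We obtain a finite set $F$ and $c>0$ such that every $(k_2,k_3)$ admits $s\in F$ and a set $\Sigma=\Sigma(k)$ with two properties:
\begin{itemize}
\item $k_2sk_3=n^-ln$, with $n^-$, $l$, $n$ in fixed compact subsets of $N^-$, $L$, $N$;
\item $\|(lnk_3^{-1}p)_\chi\|\ge c$ for all $\chi\in\Sigma$.
\end{itemize}

Now write $x=k_1e^Xk_2$ and $y=k_3e^Yk_4$, with $X=\kappa(x)$ and $Y=\kappa(y)$, and choose $s$ and $\Sigma$ as above. Put
$$b=k_1\,e^Xn^-e^{-X},\qquad f=lnk_3^{-1},\qquad b_*=l\,e^{-Y}ne^Y\,k_4.$$
The two identities follow because $l$ commutes with $\exp\fa$. As $X,Y\in\fa^+$, the two conjugations do not expand any root coordinate of $n^-$ or of $n$. Hence $b$, $f$ and $b_*$ stay in a fixed compact set.
\end{proof}

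\begin{lemma}\label{between}
For every compact set $Q_1\subset G$ there is a compact set $Q_2\subset G$ such that, for all $u\in Q_1$ and $X,Y\in\fa^+$,
$$e^{-(X+Y)}\,u\,e^{X+Y}\in Q_1\quad\Longrightarrow\quad e^{-X}\,u\,e^{X}\in Q_2.$$
\end{lemma}

\begin{proof}
Otherwise there are $u_j\in Q_1$ and $X_j,Y_j\in\fa^+$ such that, with $T_j=X_j+Y_j$, the elements $c_j=e^{-T_j}u_je^{T_j}$ lie in $Q_1$ while $e^{-X_j}u_je^{X_j}$ leaves every compact set. Passing to a subsequence, we may assume that $u_j\to u$ and $c_j\to c_\infty$. We may also assume that, for each simple root $\alpha$, the sequence $\alpha(T_j)$ is either bounded or tends to infinity.

Let $\theta$ be the set of simple roots of the second kind. It is non-empty, since $X_j$ is unbounded. Let $P_\theta=L_\theta N_\theta$ be the standard parabolic subgroup whose nilradical $\fn_\theta$ is the sum of the spaces of the positive roots involving an element of $\theta$. Let $N_\theta^-$ be the opposite unipotent group.

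The roots of $\fn_\theta$ tend to $+\infty$ along $T_j$, and all other roots stay bounded above. Put $m=\dim\fn_\theta$. After rescaling, the operators $e^{T_j}$ on $\bigwedge^m\fg$ therefore converge to a projector $\Pi$ onto the line $\bigwedge^m\fn_\theta$. From $u_je^{T_j}=e^{T_j}c_j$ we get $u\Pi=\Pi c_\infty$. So $u$ normalizes $\fn_\theta$, which means that $u\in P_\theta$. The set $L_\theta N_\theta N_\theta^-$ is an open cell containing $P_\theta$. For large $j$ we can thus write
$$u_j=l_j\,v_j\,v_j^-,\qquad l_j\in L_\theta,\quad v_j\in N_\theta,\quad v_j^-\in N_\theta^-,$$
with all three factors bounded.

Let $W_j$ stand for either $T_j$ or $X_j$. The simple roots outside $\theta$ are bounded along $W_j$. So $W_j$ stays at bounded distance from the part of $\fa$ that centralizes $L_\theta$, and $e^{-W_j}l_je^{W_j}$ is bounded. The sequence $e^{-W_j}v_je^{W_j}$ is bounded too, because $W_j\in\fa^+$.

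Taking $W_j=T_j$, we deduce that $e^{-T_j}v_j^-e^{T_j}$ is bounded. In exponential coordinates on $N_\theta^-$, the map $v\mapsto e^{-W}ve^{W}$ multiplies the component of the root $-\beta$ by $e^{\beta(W)}$. Since $\beta(X_j)\le\beta(T_j)$ for every positive root $\beta$, the sequence $e^{-X_j}v_j^-e^{X_j}$ is also bounded. Hence $e^{-X_j}u_je^{X_j}$ is bounded, a contradiction.
\end{proof}

\section{End of the proof of Theorem \ref{key}}

We now compare two factorizations of the same element. The vector $q$ will determine the Cartan projection of the first factor in all directions except those of $\Sigma^\perp$.

\begin{proof}[Proof of Theorem \ref{key}]
For each pair $(x,y)$, fix one choice of $s,\Sigma,b,b_*,f$ as in Proposition \ref{connectors}, and set $s(x,y)=s$. Below, all bounds and implied constants are independent of $z$, $q$ and the elements considered.

Fix $z$ and $q$. For each $x\in\mathcal X(z,q)$, choose an element $y$ as in the definition of this set. This attaches a set $\Sigma$ to $x$. As there are finitely many possibilities for $\Sigma$, it is enough to bound the sum over the subset $\mathcal X_\Sigma$ on which a given $\Sigma$ occurs.

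Let $x,x'\in\mathcal X_\Sigma$, and mark the data attached to $x'$ with a prime. Put
$$X=\kappa(x),\quad T=X+\kappa(y),\quad X'=\kappa(x'),\quad T'=X'+\kappa(y'),\quad u=b'^{-1}b.$$
We have $z=be^Tb_*=b'e^{T'}b_*'$. By \eqref{lipschitz}, both $T$ and $T'$ are at bounded distance from $\kappa(z)$. Moreover $e^{-T'}ue^T=b_*'b_*^{-1}$ is bounded. Hence $e^{-T}ue^T$ and $e^{-T'}ue^{T'}$ are bounded. By Lemma \ref{between}, so are
$$w=e^{-X}ue^X\qquad\text{and}\qquad w'=e^{-X'}ue^{X'}.$$
The formula for $xs$ in Proposition \ref{connectors} gives
\begin{equation}\label{quotient}
(x's')^{-1}(xs)=f'^{-1}\,w'\,e^{X-X'}\,f=f'^{-1}\,e^{X-X'}\,w\,f.
\end{equation}
We draw two conclusions.

\begin{enumerate}
\item[i.] If $\|X-X'\|\le1$, then \eqref{quotient} shows that $x'^{-1}x$ is bounded. Since $\Gamma$ is discrete, a subset of $\fa$ of diameter at most one contains $\kappa(x)$ for only $O(1)$ elements $x\in\mathcal X_\Sigma$.

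\item[ii.] The element \eqref{quotient} fixes $p$, because $xsp=x's'p=q$. Therefore the vectors
$$e^{X-X'}fp=w'^{-1}f'p\qquad\text{and}\qquad e^{X'-X}f'p=wfp$$
are bounded. For $\chi\in\Sigma$, their $\chi$-components have norms at least $c\,e^{\chi(X-X')}$ and $c\,e^{\chi(X'-X)}$ respectively. Hence
\begin{equation}\label{marked}
|\chi(X)-\chi(X')|=O(1)\qquad\text{for all }\chi\in\Sigma.
\end{equation}
\end{enumerate}

Keep $x'$ fixed, let $x$ vary in $\mathcal X_\Sigma$, and put $M=\max_{\chi\in\Sigma}\chi(X')\ge0$. By Lemma \ref{weights}(1) and homogeneity, the function $\max_{\chi\in\Sigma}\chi$ is comparable to the norm on $\fa^+$. So \eqref{marked} gives
$$\|X\|=O(1+M)\qquad\text{and}\qquad 1+M=O(1+\|X\|)=O(1+|x|).$$
By \eqref{marked} again, $X$ lies at bounded distance from the affine subspace $X'+\Sigma^\perp$. This subspace has dimension at most one, by Lemma \ref{weights}. The possible values of $X$ are thus covered by $O(1+M)$ sets of diameter one, and conclusion i shows that $\#\mathcal X_\Sigma=O(1+M)$. Each term $1/(1+|x|)$ is $O(1/(1+M))$. The sum over $\mathcal X_\Sigma$ is therefore bounded.
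\end{proof}

\begin{remark}\label{obstruction}
In the anisotropic case $\Sigma^\perp=0$, so the sets $\mathcal X(z,q)$ even have bounded cardinality. Without \textup{(H)}, the proof gives $\#\mathcal X_\Sigma=O((1+M)^r)$ with $r=\dim\Sigma^\perp$. The harmonic series in Section \ref{reduction} must then be replaced by $\sum_k(1+k)^{-r}$, which converges when $r\ge2$. The proof of Lemma \ref{weights}(2) shows that $r=0$ whenever the stabilizer of $p$ is reductive. For $\SL_d(\Z)$ with $d\ge4$, the missing case is thus that of a non-reductive stabilizer, such as the stabilizer of an integer vector.
\end{remark}

\noindent Finally, the following well-known example (compare \cite{gtt2}) shows why $\Q$-simplicity is needed, as announced in Remark \ref{limits}.

\begin{example}\label{product}
Let $\Gamma_1,\Gamma_2\subset\SL_2(\Z)$ be free groups of ranks $2$ and $3$. The group $\Gamma=\Gamma_1\times\Gamma_2$ is Zariski dense in $\SL_2\times\SL_2$, which has real rank two. Let $S$ consist of free bases of the two factors and their inverses. The ball of radius $n$ in $\Gamma_2$ has $(3\cdot5^n-1)/2$ elements, and the sphere of radius $j\ge1$ in $\Gamma_1$ has $4\cdot3^{j-1}$ elements. Therefore
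$$\p_n\big(\{1\}\times\Gamma_2\big)\underset{n\to+\infty}{\longrightarrow}\Big(1+\sum_{j\ge1}4\cdot3^{j-1}5^{-j}\Big)^{-1}=\frac13.$$
So a proper subvariety, on which $1$ is a repeated eigenvalue, carries asymptotically a third of the ball. In Step 3 of the proof of Proposition \ref{invariant}, the subalgebra $\fh$ would here be an ideal, and the vector $p$ would carry no information.
\end{example}

\end{document}
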